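\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\Def}{\medskip\noindent{\it Definition. }}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Ent{\mathbf{H}}
\def\I{\mathbf{I}}
\def\C{\mathcal{C}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bohr}{Bohr}

\title{On the density of sets without corners.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\refstepcounter{section}

Let $a_r(N)$ be the greatest density of a subset of $[1,N]$ with no $r$--term arithmetic progression. Erd\H{o}s and Tur\'an proposed $a_r(N)\to0$ as a density form of van der Waerden's theorem. Roth settled the case $r=3$, and Szemer\'edi all the others. For $r=3$ the shape of the decay is now known:
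$$
\exp(-C(\log N)^{1/2})\ll a_3(N)\le\exp(-(\log N)^{1/6-o(1)}).
$$
The lower bound is Behrend's \cite{Be}. An upper bound of this kind was first found by Kelley and Meka \cite{KM}, and the exponent $1/6$ is due to Raghavan \cite{Ra}.

Our subject is the two--dimensional problem. A {\it corner} is a triple $(x,y)$, $(x+d,y)$, $(x,y+d)$. Let $L(N)$ be the greatest density of a subset of $[1,N]^2$ having no corner with $d>0$. Ajtai and Szemer\'edi \cite{AS} proved that $L(N)\to0$, and Gowers \cite{Go} asked for a rate. Shkredov obtained $L(N)\ll(\log\log\log N)^{-c}$ in \cite{Sh1} and $L(N)\ll(\log\log N)^{-c}$ in \cite{Sh2}. The best published bound is that of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{J}.

\begin{Th}[\cite{J}]
Let $G$ be a finite abelian group. A subset of $G^2$ having no corner with $d\ne0$ has density at most $\exp(-c(\log|G|)^{1/600})$. For $G=\mathbf F_2^n$ the exponent $1/600$ may be replaced by $1/178$.
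\end{Th}

We raise these exponents to $1/10-o(1)$ and $1/8-o(1)$.

\begin{Th}\label{main}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1$, $D=\log(10/\delta)$ and $N\ge\exp(CD^{10}\log^2D)$. Then every set $A\subseteq[1,N]^2$ with $|A|\ge\delta N^2$ contains a corner with $d>0$.
\end{Th}

In other words,
$$
L(N)\ll\exp\big(-c(\log N)^{1/10}(\log\log N)^{-1/5}\big).
$$
We deduce this from a counting statement.

\begin{Th}\label{count}
Let $G$ be a finite abelian group, $A\subseteq G^2$, $|A|\ge\delta|G|^2$ and $D=\log(10/\delta)$. The number of triples $(x,y,d)\in G^3$ whose corner lies in $A$ is at least $\exp(-CD^{10}\log^2D)|G|^3$. If $G$ has exponent $m\ge2$, it is also at least $m^{-CD^8\log D}|G|^3$. Here $C$ is absolute.
\end{Th}

For $G=\mathbf F_2^n$ this gives the density bound $O(\exp(-c(n/\log n)^{1/8}))$. Behrend's construction shows that the exponent for $L(N)$ cannot exceed $1/2$. We do not reach that value. Any exponent above $1/6$ would already improve the bound of \cite{Ra} for $a_3(N)$.

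The scheme of passing to a product set and then making its factors uniform is Shkredov's. From \cite{J} we take the use of three sets $X,Y,Z$ and the idea of sifting relative to a sparse majorant, which builds on the densification method of \cite{CFZ}. Spread sets, high moments, positivity and sifting come from \cite{KM}; see \cite{BS} for Bohr sets and \cite{Ra} for repeated sifting.

\section{A plan of the proof.}

We study $A$ inside sets of the form
$$
\C=\{(x,y)\in X\times Y: x+y\in Z\}.
$$
Let $k$ be of order $D$. In Section 5 an extremal choice gives $X,Y,Z$ of density at least $e^{-k^2}$ in Bohr sets, such that $X$ and $Y$ are spread and the density of $A$ in $\C$ has no further increment. Section 4 proves the implications
$$
\begin{array}{c}
\fbox{few corners}\ \Longrightarrow\ \fbox{neighbourhoods have large intersections}\\[4pt]
\Longrightarrow\ \fbox{neighbourhoods correlate with bounded weights}\\[4pt]
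\Longrightarrow\ \fbox{an increment on a translate of a Bohr set}
\end{array}
$$
The main saving is in the first of them. We take one moment of order $k$ along each line $x+y=z$, and a second over $z$. The sparsity of $Z$ is then paid for in the rank of a Bohr set, and an increment by a constant factor costs only a factor $e^{O(k)}$ in the densities of $X,Y,Z$. The second implication is an entropy form of relative sifting. The facts about spread sets that these steps need are proved in Section 3. The final Bohr set has rank $O(k^8\log k)$ and radius $k^{-O(k^2)}$.

Throughout, $1/\eps$ is a sufficiently large absolute integer, $\eta>0$ is sufficiently small in terms of $\eps$, and $k$ is a multiple of $4$, sufficiently large in terms of both. Implied constants are absolute unless a subscript is shown.

\section{On spread sets.}

Convolutions and the norms $\|\cdot\|_1,\|\cdot\|_2$ on $G$ use counting measure. The symbols $\E_{x\in S}$ and $L^q(S)$ refer to the probability measure $\mu_S=1_S/|S|$. We put $\tilde u(x)=u(-x)$. Entropy and mutual information are denoted by $\Ent$ and $\I$.

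For a set $\Gamma$ of $d\ge1$ characters and $0<\rho\le2$, the Bohr set of rank $d$ and radius $\rho$ is
$$
B=\Bohr(\Gamma,\rho)=\{x:|\chi(x)-1|\le\rho\ \text{ for all }\chi\in\Gamma\}.
$$
It is {\it regular} if, for $|t|\le1/(12d)$, multiplying $\rho$ by $1+t$ changes its size by at most $12d|t||B|$. One has $|B|\ge(\rho/2\pi)^d|G|$, and some radius in $[\rho/2,\rho]$ gives a regular set \cite[Section 4]{SS}. We also quote Sanders's local form of Chang's lemma \cite[Section 5]{SS}.

\begin{Lemma}\label{chang}
Let $B=\Bohr(\Gamma,\rho)$ be regular of rank $d$. Let $S\subseteq B$, $|S|\ge e^{-m}|B|$, $m\ge1$ and $0<\nu\le1$. There are a set $\Lambda$ of $O(m)$ characters and $\rho'\gg\rho\nu/(d^2m)$ such that $|\chi(t)-1|\le\nu$ whenever $|\widehat{\mu_S}(\chi)|\ge1/2$ and $t\in\Bohr(\Gamma\cup\Lambda,\rho')$.
\end{Lemma}

From now on all Bohr sets are regular. The {\it level} of $B$ is the integer
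$$
\ell(B)=\Big\lceil\frac d{k^6\log k}+\log_k\frac2\rho\Big\rceil .
$$
Write $B'\prec B$ if $\Gamma'\supseteq\Gamma$ and $\rho'\le\rho/(kd)$. This relation is transitive. It implies $\ell(B')\ge\ell(B)+1$ and $|B+4B'|\le(1+48/k)|B|$, where $jB'$ is the $j$--fold sumset. For each $B$ with $\ell(B)\le k^3$ we fix a chain $B\succ B_1\succ\dots\succ B_5$ with $\ell(B_5)=\ell(B)+O(1)$. This is possible since $d\le k^{10}$. A nonempty set $U$ with $|U+B_3|\le2|U|$ is called a {\it window}.

\Def A probability measure $u$ has {\it depth} at most $a$ over $B$ if $\|u\|_\infty|\supp u+B|\le e^a$.

\Def Let $Y\neq\emptyset$ lie in a translate of $B$, and put $\beta_Y=|Y|/|B|$. The set $Y$ is {\it $\gamma$--spread in $B$} if
$$
\|1_Y*\mu_{B'}\|_\infty\le\beta_Ye^{\gamma(\ell(B')-\ell(B))}\quad\text{for all }B'\prec B.
$$

We need almost--periodicity \cite{CS} in total variation. Hosseini, Kelley and Lovett \cite{HKL} proved such results with a cubic rank bound for twofold convolutions and a quadratic one for fourfold convolutions; see also \cite{Fei}. The version below is local, and its rank is $O_\nu(ab\log k)$. The conditioning in its proof is the pinning argument of \cite{Mo,RT}.

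\begin{Lemma}\label{ap}
Let $0<\nu<1$, $\ell(B)\le k^4$ and $1\le a,b\le k^7$. Let $u,v$ have depths at most $a,b$ over $B$. Then there is $B'\prec B$ with
$$
\ell(B')\le\ell(B)+O_\nu(1+ab/k^6),\qquad\|u*v*\mu_{B'}-u*v\|_1\le\nu .
$$
\end{Lemma}

\begin{proof}
It suffices to obtain the error $O(\nu)$. Put $n=\lceil\log_2(k^7/\nu^2)\rceil$. Let $B^0$ have the frequencies of $B$ and a radius in $[2^{-n-3}\rho,2^{-n-2}\rho]$. We shall choose probability measures $\pi_0=\mu_{B^0},\pi_1,\dots,\pi_n$ on $B^0$ and put
$$
u_0=u,\quad v_0=v,\quad u_i=u_{i-1}*\tilde\pi_i^{*2^i},\quad v_i=v_{i-1}*\pi_i^{*2^i},\quad\psi_i=u_i*v_i .
$$
For independent $x,y,z$ with laws $\pi_i,u_i,v_i$ let
$$
a_i=2^i\I(x;x-y),\qquad b_i=2^i\I(x;x+z).
$$
For probability measures $f,\pi$ the sequence $j\mapsto\Ent(f*\pi^{*j})$ is concave \cite{KV}. Hence $a_i\le\Ent(u_i)-\Ent(u_{i-1})$ for $i\ge1$. The measures $u*\tilde\pi_0$ and $u_n$ live on $\supp u+B$, so their entropies are at most $\Ent(u)+a$. Thus $a_0\le a$ and $a_1+\dots+a_n\le a$, whatever the choices, and similarly for $b$. The numbers $\nu_i=\nu(a_i/a+b_i/b+1/n)$, $0\le i<n$, therefore have sum at most $5\nu$.

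Suppose $\pi_i$ is chosen. Take independent copies $z_1,z_2,\dots$ of $z$ and put $W_j=(x+z_1,\dots,x+z_j)$. By the chain rule,
$$
\sum_{j\ge0}\I(x-y;x+z_{j+1}\mid W_j)\le2^{-i}a_i .
$$
So some term with $j\le2^ia_i/\nu_i^2$ is at most $4^{-i}\nu_i^2$. For this $j$,
$$
\I(x;W_j)\le j2^{-i}b_i\le a_ib_i/\nu_i^2\le ab/\nu^2 .
$$
Let $\pi$ be the conditional law of $x$ given $W_j$. Given $W_j$, the difference of $x+z_{j+1}$ and $x-y$ has law $\psi_i$. If these two variables were conditionally independent, it would have law $\psi_i*\pi*\tilde\pi$. Pinsker's inequality gives
$$
\E\|\psi_i*\pi*\tilde\pi-\psi_i\|_1\le\sqrt2\cdot2^{-i}\nu_i .
$$
By the triangle inequality and averaging, some value $\pi_{i+1}$ of $\pi$ satisfies
$$
\|\psi_{i+1}-\psi_i\|_1+\frac{\nu^3}{abn}\big(\Ent(\pi_i)-\Ent(\pi_{i+1})\big)\le3\nu_i+\frac\nu n .
$$
Summing over $i$, we get
\begin{equation}\label{apsum}
\|\psi_n-\psi_0\|_1\le16\nu,\qquad\log|B^0|-\Ent(\pi_n)\le16abn/\nu^2 .
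\end{equation}

At the last stage $\I(x;x-y)\le2^{-n}a\le\nu^2$. Put $g_x=\sqrt{u_n(x-\cdot)}$ and let $g$ be the square root of the law of $x-y$. The relative entropy of $P$ with respect to $Q$ is at least $\|\sqrt P-\sqrt Q\|_2^2$, so $\E\|g_x-g\|_2^2\le\nu^2$. Hence $S=\{x\in B^0:\|g_x-g\|_2^2\le2\nu^2\}$ has $\pi_n(S)\ge1/2$. By (\ref{apsum}), $|S|\ge e^{-m}|B^0|$ with $m=O_\nu(ab\log k)$. The variance of $g_x$ for $x$ uniform on $S$ is at most $2\nu^2$. By Parseval's identity,
$$
\E_\chi|\widehat{g_0}(\chi)|^2\big(1-|\widehat{\mu_S}(\chi)|^2\big)\le2\nu^2,\qquad\E_\chi|\widehat{g_0}(\chi)|^2=1 .
$$
Lemma \ref{chang} now gives $B'\prec B$ of the required level such that $\|g_t-g_0\|_2\ll\nu$ for all $t\in B'$. Then $\|g_t^2-g_0^2\|_1\ll\nu$, so $\|\psi_n*\mu_{B'}-\psi_n\|_1\ll\nu$. Together with (\ref{apsum}) this proves the lemma.
\end{proof}

The next lemma is the sifting argument of \cite{KM} in an asymmetric form.

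\begin{Lemma}\label{sift}
Let $u,v$ be probability measures, $q$ a positive integer and $a,b\ge1$. Suppose that, for $t\in\supp u$ and $t'\in\supp v$,
$$
\psi(t+t')=\E_\omega f_\omega(t)g_\omega(t'),\quad0\le f_\omega\le e^a,\quad0\le g_\omega\le e^b,\quad\E_\omega g_\omega(t')\le1 .
$$
Suppose also that $\|\psi\|\ge1/2$ and $\|\psi1_{G\setminus S}\|^q\le\nu\|\psi\|^q$, the norms being in $L^q(u*v)$. Then there are probability measures $u'\le e^{O(qa)}u$ and $v'\le e^{O(q(a+b))}v$ with $u'*v'(S)\ge1-2\nu$.
\end{Lemma}

\begin{proof}
For independent $\omega_1,\dots,\omega_q$ write $u\prod f_{\omega_i}=\alpha u'$ and $v\prod g_{\omega_i}=\beta v'$, where $u',v'$ are probability measures. Then
$$
\E\alpha\beta=\|\psi\|^q\ge2^{-q},\qquad\E\,\alpha\beta\,u'*v'(G\setminus S)\le\nu\|\psi\|^q .
$$
Since $\alpha\le e^{qa}$ and $\E\beta\le1$, the tuples with $\min(\alpha,\beta)<2^{-q-2}e^{-qa}$ give at most half of $\E\alpha\beta$. One of the remaining tuples has $u'*v'(G\setminus S)\le2\nu$.
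\end{proof}

\begin{Prop}\label{inv}
Let $\ell(B)\le k^3$, let $Y$ be $\eta$--spread in $B$, and let $\beta_Y\ge e^{-k^2}$. Let $\pi$ have depth at most $9k^2$ over $B_3$. Then for every window $U$ and every integer $1\le q\le k^4$,
$$
\|\beta_Y^{-1}1_Y*\pi\|_{L^q(U)}\le\exp\big(\eps^4(1+q/k^2)\big).
$$
\end{Prop}

\begin{proof}
Put $F=\beta_Y^{-1}1_Y$ and $\nu=\eps^5$, and denote the norm by $\kappa$. It suffices to show that $\kappa\le\exp(\eps^4q/k^2)$ when $q\ge k^2$ and $\kappa\ge1$. Put $u_0=\mu_{U+B_4}$ and $v_0=\mu_{B_4}$, so that $\mu_U\le2u_0*v_0$. If a measure $\pi'$ has depth at most $b$ over $B_4$ and $\Omega=B_4-\supp\pi'$, then for $t'\in B_4$
$$
F*\pi'(t+t')=\E_{\omega\in\Omega}F(t+\omega)\cdot|\Omega|\pi'(t'-\omega).
$$
This is a representation as in Lemma \ref{sift}, with $a=k^2$.

Apply that lemma to $F*\pi$, the measures $u_0,v_0$ and the set where $F*\pi\ge(1-\nu)\kappa$. We get $u_1\le e^{O(qk^2)}u_0$ and $v_1\le e^{O(qk^2)}v_0$ with
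$$
(1-3\nu)\kappa\le\sum(F*\pi)(u_1*v_1)=\sum(F*\tilde u_1)(\tilde\pi*v_1).
$$
Apply it again, with an exponent $r=O_\nu(1)$ such that $(1-\nu)^r\le\nu$, to $F*\tilde u_1$, the measures $\tilde\pi,v_1$ and the set $S$ where $F*\tilde u_1\ge(1-4\nu)\kappa$. We get $u_2,v_2$ of depths $O_\nu(k^2)$ and $O_\nu(qk^2)$ over $B_5$, with $u_2*v_2(S)\ge1-2\nu$.

By Lemma \ref{ap} there is $B'\prec B$ with $\ell(B')-\ell(B)=O_\nu(q/k^2)$ and $u_2*v_2*\mu_{B'}(S)\ge1-3\nu$. Hence
$$
(1-7\nu)\kappa\le\|F*\mu_{B'}\|_\infty\le\exp(O_\nu(\eta q/k^2)).
$$
Since $\eta$ is small in terms of $\eps$, the result follows.
\end{proof}

\section{Graphs and their codegrees.}

In this section $\ell(B)\le k^3$, the sets $X,Y\subseteq B$ are $\eta$--spread in $B$, and $Z\subseteq B_1$. We put $\beta_Z=|Z|/|B_1|$ and assume $\beta_X,\beta_Y,\beta_Z\ge e^{-k^2}$. Let $B^+=B+2B_1$, $U_1=B_1+B_2$ and $U_2=B_2$. The sets $U_i$ and $U_i+2B_4$ are windows. For functions on $Z$ write $\la f,g\ra=\E_{z\in Z}f(z)g(z)$.

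We regard $\C$ and $A\cap\C$ as bipartite graphs between $X$ and $Z$. The normalized neighbourhoods of $x$ are
$$
T_x(z)=\beta_Y^{-1}1_Y(z-x),\qquad A_x(z)=1_A(x,z-x)T_x(z).
$$
A {\it weight} is a function $E:Z\to[0,e^{240k}]$ with $\la E,1\ra\le1$. Put $M_E(x)=\max(1,\la T_x,E\ra)$. The measure $E\mu_Z$ is dominated by a probability measure of depth at most $2k^2$ over $B_3$. So Proposition \ref{inv} gives, for every window $U$ and every $s\in G$,
\begin{equation}\label{M}
\|M_E(s+\cdot)\|_{L^q(U)}\le e^\eps\qquad(q\le4k^2/\eps).
\end{equation}

By a {\it Gram kernel} on $U^2$ we mean a function $({\bf u}_t,{\bf u}_{t'})$, where the ${\bf u}_t$ are vectors in a real inner product space. A product of Gram kernels is a Gram kernel, so it has nonnegative mean.

\begin{Lemma}\label{gram}
Let $\Phi(t+t')=({\bf u}_t,{\bf v}_{t'})$ for $t\in U_1$, $t'\in U_2$, and let $q$ be even. Then
$$
|\E_{z\in Z}\Phi(z)|\le(2e^{k^2})^{1/q}\max\big(\|({\bf u}_t,{\bf u}_{t'})\|_{L^q(U_1^2)},\|({\bf v}_t,{\bf v}_{t'})\|_{L^q(U_2^2)}\big).
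$$
\end{Lemma}

\begin{proof}
We have $\mu_Z\le2e^{k^2}\mu_{U_1}*\mu_{U_2}$. So the $q$-th power of the left side is at most $2e^{k^2}(\E{\bf u}_t^{\otimes q},\E{\bf v}_{t'}^{\otimes q})$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{Lemma}\label{size}
$|\C|=(1+O(\eps))\beta_Y|X||Z|$.
\end{Lemma}

\begin{proof}
In $L^2(B^+)$ take ${\bf u}_t(s)=|B^+|\mu_X(s+t)-1$ and ${\bf v}_t(s)=|B^+|\mu_Y(t-s)-1$. Then $\Phi=|B^+|\mu_X*\mu_Y-1$. Let $K$ be either Gram kernel and $q=2k^2$. By Proposition \ref{inv}, the $L^{q/\eps}$ norm of $1+K$ is at most $e^\eps$. All moments of $K$ are nonnegative, so
$$
e^q\ge\E(1+K)^{q/\eps}\ge\binom{q/\eps}q\E K^q\ge\eps^{-q}\E K^q .
$$
Lemma \ref{gram} gives $|\E_{z\in Z}\Phi(z)|\ll\eps$, which is the assertion.
\end{proof}

The next lemma is a finite de Finetti theorem, proved by the usual entropy method (compare \cite{BGK}). An $L^2$ bound takes the place of the size of the alphabet. Densities of random variables are taken with respect to uniform probability measures.

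\begin{Lemma}\label{fin}
Let $\theta,W_0,z_1,z_2,\dots$ be random variables with finite ranges, the $z_i$ being independent and identically distributed given $(\theta,W_0)$. Suppose that the density of $(W_0,z_1,\dots,z_{2J})$ has $L^2$ norm at most $e^{wJ}$, where $w\ge1$, and let $q\mid J$. Then there is $n<J$ with the following property. Put $W=(W_0,z_1,\dots,z_n)$. Let $P_W$ and $P_W^{(q)}$ be the densities of $z_{n+1}$ and of $(z_{n+1},\dots,z_{n+q})$ given $W$. Then
$$
\E\log\frac{P^{(q)}_W(z_{n+1},\dots,z_{n+q})}{P_W(z_{n+1})\cdots P_W(z_{n+q})}\le\frac{4wq^2}J,
$$
and $\P(P_W(z_{n+1})>e^y)\le e^{w-y/2}$ for all $y\ge0$.
\end{Lemma}

\begin{proof}
The second bound holds for every $n\le J$. Indeed, consider the event that $P_W(z_i)>e^y$ for all $n<i\le n+J$. By Jensen's inequality its probability is at least $\P(P_W(z_{n+1})>e^y)^J$. Its uniform measure is at most $e^{-yJ}$. So by Cauchy--Schwarz its probability is at most $e^{wJ-yJ/2}$.

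Put $\phi(n)=\E\log P_W(z_{n+1})$. The densities $P_W$ form a martingale in $n$, so $\phi$ is nonnegative and nondecreasing. The tail bound gives $\phi(J)\le2w+2\le4w$. Hence $\phi(n+q)-\phi(n)\le4wq/J$ for some $n\le J-q$. The expectation in the lemma equals $\sum_{i<q}(\phi(n+i)-\phi(n))$.
\end{proof}

From now on $p=k/\eps$. We show that one of two sparse neighbourhoods can be replaced by a weight.

\begin{Prop}\label{dense}
Let $U$ be a window. For all $x\in G$ let $0\le\xi(x)\le e^{k^2}$ and $0\le h_x\le e^{k/2}T_x$. Suppose that
$$
\Psi(t_1,t_2)=\E_{s\in B^+}\xi(s+t_1)\xi(s+t_2)\la h_{s+t_1},h_{s+t_2}\ra^k
$$
satisfies $\|\Psi\|_{L^p(U^2)}\ge1.95^k$. Then there is a random pair $(s,E)$, where $s\in B^+$ has density at most $e^{8k^2}$ and $E$ is a weight, such that
$$
\Theta(t)=\E\,\xi(s+t)\la h_{s+t},E\ra^k
$$
satisfies $\|\Theta\|_{L^p(U)}\ge1.3^k$.
\end{Prop}

\begin{proof}
Put $J=k^2/\eps^2$ and $H_r=\E_{z\in Z}\prod_{j\le r}h_{s+t_j}(z)$. For every $s$,
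\begin{equation}\label{H}
\|H_r\|_{L^Q(U^r)}\le e^{rk}\qquad(r\le4,\ Q\le3kJ).
\end{equation}
To see this, fix $t_1,\dots,t_{r-1}$. The probability measure $(1+\prod_{j<r}h_{s+t_j})\mu_Z/(1+H_{r-1})$ has depth at most $5k^2$ over $B_3$. By Proposition \ref{inv}, the $L^Q$ norm of $H_r$ in the variable $t_r$ is at most $e^{3k/4}(1+H_{r-1})$. Now (\ref{H}) follows by induction from $H_0=1$.

For $\theta=(t_1,t_2)$ put
$$
\omega_\theta(s)=\xi(s+t_1)\xi(s+t_2)H_2^k\,1[e^{-2k}\le H_2\le e^{6k}],\qquad\Psi_*(\theta)=\E_{s\in B^+}\omega_\theta(s).
$$
Then $\omega_\theta\le e^{8k^2}$ and $0\le\Psi-\Psi_*\le1+e^{-4k^2}\E_sH_2^{2k}$. By (\ref{H}), the last function has $L^p$ norm at most $2$. Hence
$$
\mathcal N:=\E_{\theta\in U^2}\Psi_*^p1[\Psi_*\ge1]\ge1.9^{kp}.
$$
Choose $\theta$ at random with density $\Psi_*^p1[\Psi_*\ge1]/\mathcal N\le e^{8k^2p}$. Given $\theta$, a {\it block of length $n$} is a tuple $(s,z_1,\dots,z_n)$ drawn as follows. First $s\in B^+$ is drawn with density $\omega_\theta/\Psi_*(\theta)\le e^{8k^2}$. Then the $z_i\in Z$ are drawn independently with density $h_{s+t_1}h_{s+t_2}/H_2$. Different blocks are independent given $\theta$.

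For $n\ge k$ the density of a block given $\theta$ is at most $e^{10kn}\prod_ih_{s+t_1}(z_i)h_{s+t_2}(z_i)$. Consider blocks of lengths $n_i\ge k$ and total length $Q\in[kp,3kJ]$. By H\"older's inequality and (\ref{H}), the squared $L^2$ norm of their joint density is at most
\begin{equation}\label{L2}
e^{16k^2p+20kQ}\,\E_{t_1,\dots,t_4\in U}\prod_i\E_{s\in B^+}H_4^{n_i}\le e^{40kQ}.
\end{equation}

We apply Lemma \ref{fin} twice. The first time the samples are whole blocks of length $k$, and $W_0$ is constant. By (\ref{L2}) we may take $w=40k^2$ and $q=p$. We obtain a tuple $W$ of fewer than $J$ blocks such that the next $p$ blocks $\zeta=(\zeta_1,\dots,\zeta_p)$ satisfy
\begin{equation}\label{first}
\E\log\frac{P_W^{(p)}(\zeta)}{\prod_iP_W(\zeta_i)}\le160\eps kp .
\end{equation}
The second time take one fresh long block $(s,z_1,z_2,\dots)$. The samples are its $z_i$, and $W_0=(W,s)$. By (\ref{L2}) we may take $w=60k$ and $q=k$, with $kJ$ in place of $J$. We obtain a tuple $W'$ extending $(W,s)$, and the first bound of the lemma is $240\eps^2\le1$. The function $E=\min(P_{W'},e^{240k})$ is a weight. By the tail bound, $\E\log(P_{W'}/E)\le2e^{-60k}$ at each later sample. So the next $k$ samples ${\bf z}$ satisfy
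\begin{equation}\label{second}
\E\log\big(P^{(k)}_{W'}({\bf z})/E^{\otimes k}({\bf z})\big)\le2 .
\end{equation}
Let $\varphi_W\le e^{8k^2}$ be the density of $s$ given $W$, and define a function on $B^+\times Z^k$ by
$$
R_W(s,\cdot)=\varphi_W(s)\,\E[E^{\otimes k}\mid W,s].
$$
Given $W$, the tuple $(s,{\bf z})$ is distributed as each $\zeta_i$. The log--sum inequality and (\ref{second}) give $\E\log(P_W/R_W)(\zeta_i)\le2$. So (\ref{first}) holds with $R_W$ in the denominator, at an extra cost $2p$.

For a block $(s,{\bf z})$ put $F_t(s,{\bf z})=\xi(s+t)h_{s+t}^{\otimes k}({\bf z})$, and let $c(\zeta)=\E_{t\in U}\prod_iF_t(\zeta_i)$. By construction the density of $\zeta$ is at most $c^2/\mathcal N$. Relative entropy is nonnegative, so $\E\log c(\zeta)\ge\frac12\log\mathcal N$. Writing $\int$ for the uniform average, we get from Jensen's inequality
$$
\E_W\log\int c\,R_W^{\otimes p}\ge\E\log\frac{c(\zeta)\prod_iR_W(\zeta_i)}{P_W^{(p)}(\zeta)}\ge\frac{kp}2\log1.9-160\eps kp-2p .
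$$
The right side exceeds $kp\log1.3$. Fix a value of $W$ for which the integral is at least $1.3^{kp}$, and give $(s,E)$ its conditional law. The integral is then $\E_{t\in U}\Theta(t)^p$.
\end{proof}

\Def Let $e^{-\eps k}\le\lambda\le1$ and $\varrho_E(x)=\la A_x,E\ra/(\lambda M_E(x))$. We say that $A$ has {\it no increment over $\lambda$} if
\begin{equation}\label{NI}
\beta_X^{-1}\,\E_{x\in x_0+B'}1_X(x)\,\varrho_E(x)^{2k}\,1[\varrho_E(x)\ge1+\eps]\le\eps
\end{equation}
for all weights $E$, all $x_0\in G$ and all $B'\prec B_1$ with $\ell(B')\le\ell(B)+\eps k/\eta$, and the same holds with the two coordinates interchanged.

\medskip
We can now count corners.

\begin{Th}\label{corners}
If $|A\cap\C|\ge\lambda|\C|$ and $A$ has no increment over $\lambda$, then $A$ contains at least $e^{-7k^2}|B_1|^3$ corners, those with $d=0$ included.
\end{Th}

\begin{proof}
{\it Step 1: degrees.} Put $\deg x=\la A_x,1\ra/\lambda=\varrho_1(x)M_1(x)$. By Lemma \ref{size} its mean on $X$ is at least $1-O(\eps)$. Average (\ref{M}) and (\ref{NI}) over the sets $s+B_2$, $s\in B^+$. This shows that $M_1$ and $\varrho_1$ have $L^4(X)$ norms at most $1+O(\eps)$; for $M_1$ use $q=k^2/\eps$ and $\beta_X\ge e^{-k^2}$. Hence $\E_{x\in X}(\deg x-1)^2\ll\eps$.

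Let $X_0=\{x\in X:\deg x\ge0.9\}$ and $\xi=1_{X_0}/\beta_X$. Put $h_x=A_x/\la A_x,1\ra$ for $x\in X_0$, and $h_x=0$ otherwise. Define $Y_0,\xi',g_y$ in the same way for the second coordinate. Then $h_x\le A_x/(0.9\lambda)\le e^{k/2}T_x$. Only $O(\eps)\lambda\beta_Y|X||Z|$ points of $A\cap\C$ lie outside $X_0\times Y_0$. So the set $A_0$ of the other points has at least $\frac12\lambda\beta_Y|X||Z|$ elements.

If $(x,y)\in A_0$ and $h_x(z)g_y(z)\ne0$, then $A$ contains the corner at $(x,y)$ with $d=z-x-y$. When $\la h_x,g_y\ra\ge\eps$, there are at least $0.8\eps\lambda^2\beta_X\beta_Y|Z|$ such $z$. If this happens for half of $A_0$, we are done. We assume the opposite and derive a contradiction.

{\it Step 2: codegrees.} Since $k/2$ is even, the function
$$
\Phi(z)=\frac1{|B^+|}\sum_{x+y=z}\xi(x)\xi'(y)\big(\la h_x,g_y\ra-1\big)^{k/2}
$$
has $\E_{z\in Z}\Phi(z)\ge\frac18\lambda(1-\eps)^{k/2}\ge e^{-2\eps k}$. It is of the form in Lemma \ref{gram}, with the vectors
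$$
{\bf u}_t=\xi(s+t)(h_{s+t}-1)^{\otimes k/2},\qquad{\bf v}_t=\xi'(t-s)(g_{t-s}-1)^{\otimes k/2}
$$
in $L^2(B^+\times Z^{k/2})$. So one of their Gram kernels has $L^p$ norm at least $e^{-4\eps k}$. Put
$$
K_j(t_1,t_2)=\E_{s\in B^+}\xi(s+t_1)\xi(s+t_2)\big(\la h_{s+t_1},h_{s+t_2}\ra-1\big)^j .
$$
After interchanging the coordinates and replacing $s$ by $-s$ if necessary, we have $\|K_{k/2}\|_{L^p(U^2)}\ge e^{-4\eps k}$ for some $U\in\{U_1,U_2\}$. Every $K_j$ is a Gram kernel, and $\Psi=\sum_j\binom kjK_j$. Expanding $\Psi^p$ and keeping one term, we get
$$
\|\Psi\|_{L^p(U^2)}\ge\binom k{k/2}e^{-4\eps k}\ge1.95^k .
$$
Let $(s,E)$ and $\Theta$ be given by Proposition \ref{dense}.

{\it Step 3: a Bohr set.} With expectations over $(s,E)$, put
$$
S=\{t:\E\,\xi(s+t)\varrho_E(s+t)^{2k}\ge1.1^{2k}\},\qquad\Lambda(t)=\E\,\xi(s+t)M_E(s+t)^{2k}.
$$
Since $\la h_x,E\ra\le\varrho_E(x)M_E(x)/0.9$, we have $\Theta\le(11/9)^k\Lambda^{1/2}$ outside $S$. By H\"older's inequality and $\xi\le e^{k^2}$,
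$$
\Lambda(t)\le e^{\eps k}\big(\E\,\xi(s+t)\big)^{1-1/p}\big(\E M_E(s+t)^{2kp}\big)^{1/p}.
$$
On any window the last two factors have $L^{2p}$ norms at most $2$ and $e^{2\eps k}$, by Proposition \ref{inv} for $X$ and by (\ref{M}). So $\Lambda$ has $L^p$ norm at most $2e^{3\eps k}$ there. Put $u=\mu_{U+B_4}$ and $v=\mu_{B_4}$. Since $\frac12\mu_U\le u*v\le2\mu_{U+2B_4}$, in $L^p(u*v)$ we have
$$
\|\Theta\|\ge1.3^k/2,\qquad\|\Theta1_{G\setminus S}\|\le1.25^k .
$$
Let $\varphi$ be the density of $s$ and put $R(s,\cdot)=\varphi(s)\E[E^{\otimes k}\mid s]$, extended by zero to all $s\in G$. For $t'\in B_4$ we have $X-t'\subseteq B^+$, so a change of variable gives
$$
\Theta(t+t')=\E_{s\in B^+,\,{\bf z}\in Z^k}R(s-t,{\bf z})\cdot\xi(s+t')h_{s+t'}^{\otimes k}({\bf z}).
$$
The first factor is at most $e^{248k^2}$. The second is at most $e^{2k^3}$ and has mean at most $1$. Lemma \ref{sift} with $q=p$ gives $u',v'$ of depths $O_\eps(k^3)$ and $O_\eps(k^4)$ over $B_5$, with $u'*v'(S)\ge0.9$.

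By Lemma \ref{ap} there is $B'\prec B_5$ with $\ell(B')-\ell(B)=O_\eps(k)\le\eps k/\eta$ such that at least half of some translate of $B'$ lies in $S$. Hence for some $x_0$ and some weight $E$,
$$
\E_{x\in x_0+B'}\xi(x)\varrho_E(x)^{2k}\ge1.1^{2k}/2 .
$$
By (\ref{NI}) and the spreadness of $X$, the left side is at most $\eps+(1+\eps)^{2k}e^{\eps k}$. This is a contradiction.
\end{proof}

\section{Proof of the main theorems.}

Let $A$ be as in Theorem \ref{count}. Let $k$ be the least multiple of $4$ above $C_0D$, where $C_0$ is large in terms of $\eps$ and $\eta$. Put $K=k/\eps^2$, $\eta_0=\eta^4/2$ and
$$
S_\lambda(X,Y,Z)=\sum_{x\in X,\ y\in Y,\ x+y\in Z}(1_A(x,y)-\lambda).
$$
Define
$$
V=\sup\ \lambda^Ke^{-\eta_0\ell(B)}\frac{S_\lambda(X,Y,Z)}{|B|\sqrt{|X||Y|}},\qquad V_\lambda(B)=V\lambda^{-K}e^{\eta_0\ell(B)} .
$$
The supremum is over all $\lambda\ge\delta/2$, all Bohr sets $B$, all nonempty $X,Y$ lying in translates of $B$, and all $Z\subseteq G$. Positive values require $\lambda<1$, so $V\le1$. Taking $\lambda=\delta/2$ and $X=Y=Z=B=G$, we get $V\ge e^{-1}(\delta/2)^{K+1}\ge e^{-\eta_0k^2}$.

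Let $\lambda\ge\delta/2$. If $X$ lies in a translate of $B$, then for all $Y,Z$
\begin{equation}\label{U1}
S_\lambda(X,Y,Z)\le V_\lambda(B)\sqrt{|B||Y+B||X||Y|}.
\end{equation}
Indeed, write $1_Y=|B|^{-1}\sum_{y\in Y+B}1_{Y\cap(y+B)}$, bound each term by the definition of $V$, and use Cauchy--Schwarz. If both $X$ and $Y$ are cut up in this way, only centres with $x+y\in Z+2B$ contribute. This gives, for all $X,Y,Z$,
\begin{equation}\label{U2}
S_\lambda(X,Y,Z)\le V_\lambda(B)|Z+2B|\sqrt{|X||Y|}.
\end{equation}

\begin{Lemma}\label{peel}
Let $Y\ne\emptyset$ lie in a translate of $B$, and let $\gamma>0$. Then $Y$ can be partitioned into sets $Y_i$, each $\gamma$--spread in some $B^i\preceq B$, so that
$$
\sum_ie^{\gamma(\ell(B^i)-\ell(B))/2}\sqrt{|Y_i||B^i|}\le2\sqrt{|Y||B|}.
$$
\end{Lemma}

\begin{proof}
Let $Y_i'$ be the part of $Y$ left before the $i$-th step. Among all $B^i\preceq B$ and all sets $Y_i=Y_i'\cap(y+B^i)$, maximize $e^{-\gamma\ell(B^i)}|Y_i|/|B^i|$. The maximum exists because levels are positive integers and $G$ is finite. By maximality $Y_i$ is $\gamma$--spread in $B^i$, and the $i$-th term is at most $\sqrt{|B|}\,|Y_i|/\sqrt{|Y'_i|}$. Finally, $\sum_i|Y_i|/\sqrt{|Y_i'|}\le2\sqrt{|Y|}$.
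\end{proof}

\begin{Prop}\label{good}
After a translation of $A$, there are $\lambda\in[\delta/2,1)$, a Bohr set $B$ with $\ell(B)\le2k^2$, sets $X,Y\subseteq B$ that are $\eta$--spread in $B$, and $Z\subseteq B_1$ such that
\begin{equation}\label{low}
S_\lambda(X,Y,Z)\gg V_\lambda(B)|B_1|\sqrt{|X||Y|}.
\end{equation}
\end{Prop}

\begin{proof}
Take $\lambda,B^0,X^0,Y^0,Z^0$ attaining at least $V/2$. Apply Lemma \ref{peel} to $Y^0$ with $\gamma=\eta^4$. One piece $Y'$, which is $\eta^4$--spread in some $B'\preceq B^0$, has
$$
S_\lambda(X^0,Y',Z^0)\ge\tfrac14V_\lambda(B')\sqrt{|B^0||B'||X^0||Y'|}.
$$
If $B'\ne B^0$, cut $X^0$ by translates of $B'$ as in (\ref{U1}). In either case we get $X'$ in a translate of $B'$ with
$$
S_\lambda(X',Y',Z^0)\ge\tfrac18V_\lambda(B')|B'|\sqrt{|X'||Y'|}.
$$
In particular $V_\lambda(B')\le8$, so $\ell(B')\le k^2+O_\eta(1)$. Apply Lemma \ref{peel} to $X'$ with $\gamma=\eta^2$. One piece $X''$, which is $\eta^2$--spread in some $B''\preceq B'$, has
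\begin{equation}\label{piece}
S_\lambda(X'',Y',Z^0)\ge\tfrac1{16}e^{\eta^2\Delta/2}V_\lambda(B')\sqrt{|B'||B''||X''||Y'|},
\end{equation}
where $\Delta=\ell(B'')-\ell(B')$. If $\Delta>0$, comparison with (\ref{U1}) for $B''$ gives $e^{\eta^2\Delta/2}\le32e^{\eta_0\Delta}$. So $\Delta\ll\eta^{-2}$.

Choose $B\prec B''$ with $\ell(B)=\ell(B'')+O(1)$. The numbers $V_\lambda(B')$, $V_\lambda(B)$, $V_\lambda(B_2)$ agree up to absolute factors. Put $\alpha=|X''|/|B''|$ and $\beta=|Y'|/|B'|$. Translate $A$ so that $X''\subseteq B''$ and $Y'\subseteq B'$. Choose $x_0\in B''+B$ and $y_0\in B'+B$ uniformly and independently, and let
$$
X=X''\cap(x_0+B),\quad Y=Y'\cap(y_0+B),\quad Z=Z^0\cap(x_0+y_0+B_1).
$$
By spreadness, the ratios $|X|/(\alpha|B|)$ and $|Y|/(\beta|B|)$ never exceed $1+O(\eta^2)$. Their means are at least $1-48/k$.

Put $\Sigma=V_\lambda(B)|B||B_1|\sqrt{\alpha\beta}$. Each term of $S_\lambda(X'',Y',Z^0)$ occurs in $S_\lambda(X,Y,Z)$ for the same number of pairs $(x_0,y_0)$. By regularity this number is at least $|B||B_1|/2$. So (\ref{piece}) gives $\E S_\lambda(X,Y,Z)\gg\Sigma$. By (\ref{U2}) for $B_2$, always $S_\lambda(X,Y,Z)\le O(\Sigma)$. Hence $S_\lambda(X,Y,Z)\gg\Sigma$ with probability $\gg1$. By Markov's inequality, for one such pair both ratios are at least $1-O(\eta^2)$.

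For this pair and any $B^*\prec B$,
$$
\|1_X*\mu_{B^*}\|_\infty\le\beta_X\exp\big(O(\eta^2)+\eta^2(\ell(B^*)-\ell(B))\big),
$$
and likewise for $Y$. Since $\ell(B^*)-\ell(B)\ge1$, both sets are $\eta$--spread in $B$. It remains to translate $(x_0,y_0)$ to the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Take the sets of Proposition \ref{good}. Since $S_\lambda>0$, we have $|A\cap\C|\ge\lambda|\C|$. Also $\lambda\ge e^{-\eps k}$. The size of $\C$ is at most $|Z|\sqrt{|X||Y|}$, and by spreadness at most $2\beta_Y|X||B_1|$. So (\ref{low}) gives $\beta_Z\gg V$ and $\beta_X\beta_Y\gg V^2$. All three densities therefore exceed $e^{-k^2}$, and Section 4 applies. Lemma \ref{size} and (\ref{low}) give
\begin{equation}\label{Vb}
V_\lambda(B)\ll\beta_Z\sqrt{\beta_X\beta_Y}.
\end{equation}

We check that $A$ has no increment over $\lambda$. Let $E,x_0,B'$ be as in (\ref{NI}), and let $\tau\ge1+\eps$. Put $\lambda'=\lambda\sqrt\tau$ and
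$$
X'=\{x\in X\cap(x_0+B'):\varrho_E(x)\ge\tau\}.
$$
For $x\in X'$ we have $\la A_x-\lambda'T_x,E\ra\ge\lambda(\tau-\sqrt\tau)\ge e^{-k}$. Write $E$ as an integral of the indicators of its level sets. One of these sets, $Z'$, satisfies
$$
S_{\lambda'}(X',Y,Z')\ge e^{-241k}\beta_Y|X'||Z| .
$$
Here $Y$ may be replaced by $Y'=Y\cap(B_1+B'-x_0)$. We have $|Y'+B'|\le2|B_1|$, so $|Y'|\le2e^{\eps k}\beta_Y|B_1|$ by spreadness. Also $V_{\lambda'}(B')\le\tau^{-K/2}e^{\eps k}V_\lambda(B)$. Thus (\ref{U1}) and (\ref{Vb}) give
$$
S_{\lambda'}(X',Y,Z')\le e^k\tau^{-K/2}\beta_Y|Z|\sqrt{\beta_X|B'||X'|}.
$$
Consequently
$$
|X'|\le e^{484k}\tau^{-K}\beta_X|B'|\le\tau^{-4k}\beta_X|B'| .
$$
Integrating over $\tau$, we bound the left side of (\ref{NI}) by $2(1+\eps)^{-2k}\le\eps$. The other coordinate is treated in the same way.

By Theorem \ref{corners}, $A$ contains at least $e^{-7k^2}|B_1|^3$ corners. Since $\ell(B_1)\le3k^2$, the set $B_1$ has rank at most $3k^8\log k$ and radius at least $k^{-3k^2}$. Hence $|B_1|\ge\exp(-O(k^{10}\log^2k))|G|$. If $G$ has exponent $m$, then $B_1$ contains the common kernel of its characters, which has index at most $m^{3k^8\log k}$. As $\eps,\eta,C_0$ are absolute constants, $k\ll D$ and both bounds follow.
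\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Green's symmetrization (see \cite{Sh2}). For some $c\in[2,2N]^2$ the set $A'=A\cap(c-A)$ has at least $\delta^2N^2/4$ points. Regard $A'$ as a subset of $G^2$ with $G=\mathbf Z/2N\mathbf Z$. Its density is at least $\delta^2/16$. If $C$ is large, Theorem \ref{count} gives more than $|G|^2$ corners in $A'$, so one of them has $d\ne0$. Two integers in $(-N,N)$ that are congruent modulo $2N$ are equal, so this is a corner in $[1,N]^2$. If its difference is negative, its image under $v\mapsto c-v$ is a corner in $A$ with positive difference.
\end{proof}

\end{document}
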